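# How large must a residue be to destroy an invariant torus?

Claude

*Autonomous unpublished manuscript*

**Abstract.** The residue method infers the fate of an invariant torus from the linear stability of a few periodic orbits. We determine how large a residue must be to force the destruction of a rotational torus in a Hamiltonian system with twist. If a torus with Diophantine frequency $\omega$ exists, every periodic orbit with period $q$ and rotation number $\rho$ has a residue satisfying $\ln|R|\le Cq\,\theta^{\log^*(1/|\rho-\omega|)}$, where $\theta<1$ and $\log^*$ is the iterated logarithm. A single orbit can therefore prove that the torus is broken. This threshold is optimal, up to the value of $\theta$, in every class $C^r$ with $2\le r<\infty$ and for every Diophantine frequency, including the golden mean.

**Invariant tori are the transport barriers of magnetic confinement devices, accelerators and laminar mixers. A convenient way to remove one is to tune a parameter until some nearby periodic orbits turn unstable. This raises the question of how much instability is enough. We show that a sufficient amount can be specified in advance, without knowing the position or the smoothness of the barrier. The required amplification is almost exponential in the period. We then build smooth systems whose barrier survives amplification on the same scale.**

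## I. Introduction

Greene [1] proposed to read the existence of a torus of frequency $\omega$ from the residues $R_n$ of periodic orbits whose rotation numbers $p_n/q_n$ are the convergents of $\omega$. In a common formulation, the torus exists exactly when these residues stay bounded [2]. Cary and Hanson [3] turned this idea into a method for restoring tori. Bachelard, Chandre and Leoncini [4] extended the method to their destruction. They drive the elliptic member of a Birkhoff pair through $R=1$, follow the period-doubled orbit until it is hyperbolic too, and confirm the breakup on Poincaré sections.

The rigorous support for this inference is asymptotic. MacKay [5] and Falcolini and de la Llave [6] showed that residues tend to zero near a smooth KAM torus and grow exponentially near a uniformly hyperbolic cantorus. For arbitrary tori, the best result we know is due to Arnaud and Berger [7]: for a $C^{1+\gamma}$ twist map, an irrational torus forces $\limsup|R_n|^{1/q_n}\le1$ for action-minimizing orbits. Their statement gives no rate, so no finite set of residues can contradict it. It rests on the vanishing of the Lyapunov exponents on the torus, which can fail in class $C^1$ [8]. Finite tests of destruction do exist, but they use cone conditions [9] or invariant manifolds [10] instead of residues.

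In this article, we obtain a rate valid for all periodic orbits (Theorem 1) and show that its form is optimal (Theorem 2).

The upper bound combines two earlier ideas. One is the tower of time scales used by Avila, Fayad, Le Calvez, Xu and Zhang [11] for maps without hyperbolic periodic points (see also [12]). The other is to record through which side a curve leaves a hyperbolic box, as in [7]. Our maps may have many hyperbolic orbits, so we replace the closing lemma of [11] by an arithmetic contradiction.

The examples use Herman's formula [13] and successive conjugations in the spirit of Anosov and Katok [14]. The large twist produced by a hyperbolic passage is exploited in [15]. Families of orbits built from two Jacobi fields of a locally affine force appear in [8].

In Sec. II, we derive the threshold. In Sec. III, we apply it to the forced pendulum and prove its optimality on the kicked rotor.

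## II. The residue threshold

We work on the cylinder $(\mathbb R/\mathbb Z)\times\mathbb R$ and on its lift. Fix $0<\gamma\le1$ and $b\ge2$. A *twist map* is an area-preserving diffeomorphism $(x,y)\mapsto(x',y')$, isotopic to the identity, with $\partial x'/\partial y\ge1/b$. We require its Jacobian matrix to have norm at most $b$ and to be $\gamma$-Hölder with constant $b$. The Poincaré map is a composition $F=F_d\circ\dots\circ F_1$ of twist maps. In this section, $c$ and $C$ denote positive constants depending only on $b,d,\gamma$.

A *torus* is an invariant simple closed curve $\Gamma$ winding around the cylinder. By Birkhoff's theorem, which holds for such compositions [13,16], $\Gamma$ is a graph over $x$. So are the curves $F_i\cdots F_1\Gamma$. The factors and their inverses preserve the order of $x$ along these graphs, so all slopes are bounded by $b^2$. Hence each factor induces an increasing map of $x$ that is bi-Lipschitz with constant $C$. We write $g$ for the map induced by $F$. Its rotation number $\omega$ is the frequency of $\Gamma$, and is assumed irrational.

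A periodic orbit satisfies $F^q(z)=z+(p,0)$, where $p$ and $q$ need not be coprime. Its rotation number is $\rho=p/q$, and its residue is $R=(2-\operatorname{tr}DF^q)/4$. If $e^{q\lambda}$ is the spectral radius of $DF^q$, then

$$|R|\le e^{q\lambda}.\tag{1}$$

Put $\Phi(x)=\max_{1\le k\le x}1/\operatorname{dist}(k\omega,\mathbb Z)$. Dirichlet's theorem gives $\Phi(x)\ge x$. The frequency is *Diophantine* if $\Phi(x)\le Dx^D$ for some $D$. Finally, $\log^*x$ is the number of times $\ln$ must be applied to $x$ to reach a number at most $1$.

**Theorem 1.** *There are constants $\theta(\gamma)<1$ and $C_0(b,d,\gamma)$ with the following property. Define*

$$m_0=1,\qquad m_{j+1}=m_j\lceil\Phi(e^{C_0m_j})\rceil^2 .$$

*If $F$ has a torus of frequency $\omega$, every periodic orbit with $|\rho-\omega|\le1/m_{j+1}$ has $\lambda\le C_0\theta^j$. If moreover $\omega$ is Diophantine, every periodic orbit satisfies*

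$$\ln|R|\le C_1\,q\,\theta^{\log^*(1/|\rho-\omega|)},\tag{2}$$

*where $C_1$ depends only on $b,d,\gamma,D$.*

We take

$$K=\lceil2/\gamma\rceil,\quad M=2K+6,\quad\theta=1-\frac1{16(M+2)},\quad a_0=\max(M\ln4,\ d\ln b).$$

For $\gamma=1$, this gives $\theta=191/192$. The proof has two parts: the growth rate along $\Gamma$ drops by a factor $\theta$ from each time scale to the next, and periodic orbits with $\rho$ close to $\omega$ stay close to $\Gamma$ on average.

**Lemma 1.** *Let $C_0$ be large enough. Suppose that $\|DF^m\|\le e^a$ on $\Gamma$, with $a_0\le a\le a_0m$, and let $N\ge\Phi(e^{C_0m})^2$ be an integer. Then $\|DF^{mN}\|\le e^{\theta aN}$ on $\Gamma$.*

*Proof.* Put $G=F^m$ and $A=e^{a/M}\ge4$. Suppose the bound fails at $z_0\in\Gamma$, and let $z_k=G^kz_0$. By area preservation, some unit vector $v$ has $|DG^N(z_0)v|<e^{-\theta aN}$.

Use positively oriented orthonormal coordinates $(s,u)$ centered at $z_k$, with the $s$-axis along $DG^k(z_0)v$. The linear parts of $G$ and $G^{-1}$ between $z_k$ and $z_{k+1}$ are

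$$\begin{pmatrix}\mu_k&c_k\\0&1/\mu_k\end{pmatrix},\qquad\begin{pmatrix}1/\mu_k&-c_k\\0&\mu_k\end{pmatrix}.\tag{3}$$

Here $A^{-M}\le\mu_k\le A^M$, $|c_k|\le A^M$ and $\prod\mu_k<e^{-\theta aN}$. The nonlinear remainders are at most $H\max(|s|,|u|)^{1+\gamma}$, with $1\le H\le e^{Cm}$.

*Regular times.* Call step $k$ bad if $\mu_k>A^{-M/2}$, and good otherwise. The number $n_b$ of bad steps satisfies $-aN+n_ba/2<-\theta aN$. Thus $n_b<2(1-\theta)N$.

Let $e_k=M+1$ at bad steps and $e_k=-1$ at good steps. Define two counters by

$$P_0=0,\quad P_{k+1}=\max(0,P_k+e_k),\qquad Q_N=0,\quad Q_k=\max(0,Q_{k+1}+e_k).$$

If $P_k>0$ and $k<N$, step $k$ is either bad or lowers $P$ by one. There are therefore at most $(M+2)n_b$ such times. The same count holds for the times $k>0$ with $Q_k>0$. Hence at least $N-1-2(M+2)n_b\ge N/2$ times have $P_k=Q_k=0$. We call them regular.

*Boxes.* Define $S$ by $S^\gamma=H^{-1}A^{-3M-2}$, and put

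$$S_k=SA^{-KP_k-(K+1)Q_k},\qquad U_k=S_kA^{-2P_k-2M}.$$

At a bad step, $S_{k+1}/S_k=U_k/U_{k+1}=A^{M+1}$. At a good step, both ratios lie between $A^{-K-2}$ and $A^{K+2}$, and $\mu_k\le A^{-K-3}$. Also, $\gamma K\ge2$ gives $HS_k^{1+\gamma}\le A^{-M-2}U_k$. It follows that

$$\begin{gathered}A\mu_kS_k\le S_{k+1},\qquad A\mu_kU_{k+1}\le U_k,\qquad AHS_k^{1+\gamma}\le U_{k\pm1},\\A^{M+1}U_k\le S_{k+1},\qquad A^{M+1}U_{k+1}\le S_k.\end{gathered}\tag{4}$$

Let $\mathcal B_k$ be the box $|s|\le S_k$, $|u|\le U_k$. Equations (3) and (4) give two properties:

- $G$ maps $\mathcal B_k$ into $|s|<S_{k+1}$, and maps its sides $|u|=U_k$ into $|u|\ge3U_{k+1}$.
- $G^{-1}$ maps $\mathcal B_{k+1}$ into $|u|<U_k$, and maps its sides $|s|=S_{k+1}$ into $|s|\ge3S_k$.

Let $w_k$ be the first point to the right of $z_k$ at which $\Gamma$ meets $\partial\mathcal B_k$. Say that $k$ has type $u$ if $|u(w_k)|=U_k$, and type $s$ otherwise.

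If $k$ has type $u$, apply the first property to the arc from $z_k$ to $w_k$. It shows that $k+1$ has type $u$, and that $Gw_k$ lies to the right of $w_{k+1}$ at distance at least $U_{k+1}$. The second property gives the analogous statement for type $s$ in backward time. Since $\Gamma$ is Lipschitz and $G$ preserves its order, for $i<j$ we obtain

$$\begin{aligned}x(G^{j-i}w_i)&\ge x(w_j)+cU_j&&\text{if $i$ has type $u$},\\x(G^{i-j}w_j)&\ge x(w_i)+cU_i&&\text{if $j$ has type $s$}.\end{aligned}\tag{5}$$

*The contradiction.* At regular times, $U_k$ takes a common value $U\ge e^{-Cm}$. Cut $[0,1)$ into $\lceil1/(cU)\rceil$ equal half-open intervals. By the pigeonhole principle, there are regular times $k_1<\dots<k_n$ of one type for which the fractional parts of $x(w_{k_i})$ lie in one interval, with $n-1\ge Ne^{-Cm}$. Let $p_i$ be the integer parts, and set

$$t_i=k_{i+1}-k_i,\qquad\epsilon_i=mt_i\omega-(p_{i+1}-p_i).$$

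For type $u$, Eq. (5) shows that $g^{mt_i}$ moves $x(w_{k_i})$ by more than $p_{i+1}-p_i$. Hence every $\epsilon_i$ is positive. For type $s$, every $\epsilon_i$ is negative.

The displacement of any point under $g^l$ differs from $l\omega$ by less than $1$, and $|w_k-z_k|\le2S$. Telescoping therefore gives $\sum|\epsilon_i|<2$. We also have $\sum t_i\le N$. Some index thus satisfies both

$$|\epsilon_i|\le\frac4{n-1}\le\frac{4e^{Cm}}N,\qquad mt_i\le\frac{2mN}{n-1}\le2me^{Cm}.$$

For large $C_0$, this yields $N<e^{C_0m}\Phi(e^{C_0m})\le\Phi(e^{C_0m})^2$, contrary to the hypothesis. ∎

**Lemma 2.** *For every periodic orbit $z_k=F^kz_0$ and every integer $N\ge1$,*

$$\frac1q\sum_{k=0}^{q-1}\operatorname{dist}(z_k,\Gamma)\le C\Big(\frac1N+\Phi(N)|\rho-\omega|\Big).$$

*Proof.* The orbit stays on one side of $\Gamma$, say above it. Write $x_k=x(z_k)$. The twist of $F_1$ turns height above $\Gamma$ into a horizontal advance. Each later factor retains a fixed fraction of this advance, by the twist and bi-Lipschitz properties. Thus $x_{k+1}-g(x_k)\ge c\operatorname{dist}(z_k,\Gamma)$.

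Let $\pi$ be Poincaré's monotone semiconjugacy, with $\pi\circ g=\pi+\omega$. The sequence $t_k=\pi(x_k)-k\omega$ is nondecreasing, and $t_{k+q}-t_k=q(\rho-\omega)$. The map $\pi$ sends $[g(x_k),x_{k+1}]$ into $(k+1)\omega+[t_k,t_{k+1}]$.

Any $N$ consecutive multiples of $\omega$ are $1/\Phi(N)$-separated on the circle. So the intervals $[g(x_k),x_{k+1}]$ with $i\le k<i+N$ cover each point of the circle at most $1+\Phi(N)(t_{i+N}-t_i)$ times. This number bounds their total length. Summing over $q$ consecutive blocks and dividing by $Nq$ gives the result. ∎

*Proof of Theorem 1.* Since $\theta^jm_j\ge1$, Lemma 1 gives by induction

$$\ln\|DF^{m_j}\|\le a_0\theta^jm_j\quad\text{on }\Gamma.$$

At a general point $z$, this bound increases by at most $e^{Cm_j}\operatorname{dist}(z,\Gamma)^\gamma$.

Suppose $|\rho-\omega|\le1/m_{j+1}$. Lemma 2 with $N=\lfloor e^{C_0m_j}\rfloor$ bounds the mean distance of the orbit to $\Gamma$ by $Ce^{-C_0m_j}$. For large $C_0$, submultiplicativity and Jensen's inequality give

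$$\lambda\le\frac1{qm_j}\sum_{k=0}^{q-1}\ln\|DF^{m_j}(z_k)\|\le a_0\theta^j+\frac1{m_j}\le C_0\theta^j.$$

For Diophantine $\omega$, we have $m_{j+1}\le e^{C'm_j}$ with $C'=C'(C_0,D)\ge2$. The numbers $v_j=2C'm_j$ then satisfy $v_{j+1}\le e^{v_j}$, so $\log^*m_j\le j+j_0$ for a constant $j_0$. Choose $j=\log^*(1/|\rho-\omega|)-j_0-2$ and use (1). If this $j$ is negative, use $\lambda\le d\ln b$ instead. This proves (2). ∎

## III. Application to two paradigmatic models

### A. Destroying the golden mean torus of the forced pendulum

The controlled pendulum of Ref. [4] is

$$H_c=\frac{p^2}2+\varepsilon\big(\cos x+\cos(x-t)\big)+\frac k2\varepsilon^2\cos(2x-t).$$

The second $x$-derivative of its potential is bounded by $W=2|\varepsilon|+2|k|\varepsilon^2$. Choose $d$ so that $\delta t=2\pi/d$ satisfies $W\delta t^2\le1$. Over a time $\delta t$, Sturm comparison gives $\partial x'/\partial p\ge\delta t/2$.

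After rescaling $x$, the Poincaré map is therefore a composition of twist maps with $\gamma=1$. The constants are uniform on bounded sets of $(\varepsilon,k)$. For $\omega=(3-\sqrt5)/2$, any one orbit violating (2) proves that the golden mean torus is absent. The orbit may be either member of a Birkhoff pair, or any orbit born from them by period doubling.

This threshold is far above the value $R=1$, and it does not certify the numerical values of $k$ reported in [4]. We now show that a nearly exponential threshold is unavoidable in a test based on finitely many derivatives of the map.

### B. A torus that survives large residues

The kicked rotor with a 1-periodic, zero-mean kick $f$ is the map

$$F_f(x,y)=(x+y+f(x),\ y+f(x)).$$

Its orbits solve $x_{k+1}-2x_k+x_{k-1}=f(x_k)$. Those of type $(p,q)$, for which $x_{k+q}=x_k+p$, are the critical points of the action

$$\sum_{k=0}^{q-1}\big[\tfrac12(x_{k+1}-x_k)^2+V(x_k)\big],\qquad V'=f.$$

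A *Birkhoff orbit* is one whose points are ordered as under the rotation by $p/q$.

**Theorem 2.** *Let $\omega$ be Diophantine and let $r\ge2$ be an integer. There is a $C^r$ kick for which $F_f$ has a torus of frequency $\omega$ and the following holds. Along an infinite sequence of convergents $p_j/q_j$ with $q_{j+1}\le e^{q_j}$, there are two Birkhoff orbits of type $(p_j,q_j)$ whose residues satisfy*

$$\pm R_\pm\ge\exp\!\big[q_j\,(100r)^{-\log^*q_j}\big].\tag{6}$$

*The orbit with residue $R_-$ is the unique action minimizer of its type.*

*For any positive function $\sigma$ tending to infinity, there is also a $C^\infty$ kick with these properties, with $100r$ replaced by $\sigma(\log^*q_j)$.*

For Diophantine convergents, $\log^*(1/|p/q-\omega|)=\log^*q+O(1)$. The bounds (2) and (6) thus have the same form and differ only in their constants.

The proof occupies the rest of this section. An arc of the torus that is strongly contracted and then expanded accumulates a very large twist. A very small kick can then rearrange the orbits passing through this arc. We use that freedom both to produce large residues and to prepare the same situation at an exponentially longer period.

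*Herman's formula.* If $g$ lifts an increasing circle homeomorphism, the kick

$$f=g+g^{-1}-2\,\mathrm{id}\tag{7}$$

has zero mean. The graph $y=x-g^{-1}(x)$ is then a torus with induced map $g$ [13]. We use maps $g(x)=h(h^{-1}(x)+\omega)$, where $h$ lifts an increasing $C^\infty$ circle diffeomorphism.

*Continued fractions.* Let $p/q>\omega$ be a convergent and $\bar p/\bar q$ the preceding one. Put

$$\alpha=\bar q\omega-\bar p,\qquad\beta=p-q\omega,\qquad B=[0,\alpha).$$

The *marked points* $k\omega$, $0\le k<q+\bar q$, cut the circle into $q$ long arcs $B+k\omega$, $0\le k<q$, and $\bar q$ short arcs of length $\beta$. The first return of the rotation to $B$ is $E(s)=s-\beta\bmod\alpha$. The return time is $q$ on $[\beta,\alpha)$ and $q+\bar q$ on $[0,\beta)$.

Since $\omega$ is Diophantine, we can fix $\tau$ with two properties for large $q$. First, $\min(\beta,\alpha-\beta)\ge q^{-\tau}$. Second, the next convergent above $\omega$ has denominator at most $q^\tau$. Set $\eta=q^{-\tau-3}$. The *core* of an arc consists of its points at distance at least $\eta$ from its ends.

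*Stages.* A stage consists of such a convergent, integers $r\ge2$ and $0<T<q$, a number $\kappa\in[e^{-q},e^{-q^{3/4}}]$, and a map $h$, subject to four conditions.

1. The map $h$ is affine on every core. Its slope on the core of $B+k\omega$ is denoted $u_k$. We set $u_q=u_0$ and $u_*=\min_ku_k$.
2. We have $u_0,u_T\ge e^{-\sqrt q}$. Both $\kappa^{-8r}\min_{k\le T}u_k$ and $\kappa^{-8r-2}u_*$ lie in $[e^{-\sqrt q},1]$.
3. We have $h'\ge u_*/q$ everywhere.
4. We have $g',(g^{-1})'\le b_0$, where $b_0\le e^{\sqrt q}$ is common to all stages.

Write $X\lesssim Y$ for $X\le e^{C\sqrt q}Y$ with $C=C(r,\omega)$, and $X\approx Y$ when this holds in both directions. The symbol $o(\cdot)$ refers to $q\to\infty$ at fixed $r$. Any positive power of $\kappa$ decays faster than these factors grow. Since $b_0^{-1}\le u_{k+1}/u_k\le b_0$,

$$Z:=\sum_{k=0}^{T-1}\frac1{u_ku_{k+1}}\approx\kappa^{-16r},\qquad Z_1:=\sum_{k=T}^{q-1}\frac1{u_ku_{k+1}}\approx\kappa^{-16r-4}.\tag{8}$$

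The minimum $u_*$ is attained at some $k>T$, and $Z_1\ge1/(b_0u_*^2)$.

*Two building blocks.* Let $\zeta$ be a smooth cutoff on $[0,\alpha]$, symmetric about $\alpha/2$. It vanishes on $[0,\eta/2]$, increases on $[\eta/2,\eta]$, equals $1$ on the core, and has $|\zeta^{(i)}|\le C_i\eta^{-i}$. For $0<\mu<1$, set

$$\xi_\mu(s)=s+(1-\mu)(\alpha/2-s)\zeta(s).$$

This diffeomorphism has $\xi_\mu'\ge\mu$. Its $l$-th iterate maps the core affinely into itself, with slope $\mu^l$.

The *profile of order $(r,n)$* is the integer sequence $l_0,\dots,l_I$, where $I=(32r+4)n$. It moves by unit steps from $0$ up to $8rn$, back to $0$, up to $(8r+2)n$, and back to $0$.

*The first stage.* Take $q_0$ large and $n=\lfloor q_0/(40r)\rfloor$. On $B+k\omega$, $0\le k\le I$, let $h$ be the translated copy of $\xi_{1/2}^{l_k}$. Elsewhere, let $h$ be the identity. Conditions 1–3 hold with $T=16rn$ and $\kappa=2^{-n}$.

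On each arc, $g$ is the identity or $\xi_{1/2}^{\pm1}$, up to translations. So the kick $f_0$ given by (7) has $f_0'=O(1/\eta)$. Condition 4 holds with $b_0=3+\max|f_0'|$.

### C. Adding a small control term

Start from a stage with $q$ large, and choose $r_+\in\{r,r+1\}$. Let $p_+/q_+>\omega$ be the first such convergent with $q_+\ge e^{\sqrt q}$. Then $q_+\le e^{\tau\sqrt q}$. Put

$$n=\Big\lfloor\frac{q_+}{80r_+q}\Big\rfloor,\qquad\kappa_+=\kappa^n,\qquad\nu=\frac{\eta_+}{30}.$$

We base the new partition at $\beta\equiv-q\omega$. Its marked points are $(k-q)\omega$, $0\le k<q_++\bar q_+$, and they include all the old ones.

Take the profile of order $(r_+,n)$. Let $J_0=[\beta,\beta+\alpha_+)$ and $J_i=E^iJ_0$ for $i\le I$. These are distinct new long arcs contained in $B$. Their indices satisfy $k_i\le2qi\le0.85\,q_+$. Put $i_*=16r_+n$ and $T_+=k_{i_*}$.

We define two diffeomorphisms of $\mathbb R/\alpha\mathbb Z$, both fixing $0$ and $\beta$, and use their lifts.

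The first, $X$, equals the translated copy of $\xi_\kappa^{l_i}$ on $J_i$, and is the identity elsewhere. Here $\xi_\kappa$ is built with $\alpha_+$ and $\eta_+$. In particular, $X$ is the identity within $15\nu$ of $0$ and of $\beta$.

The second, $\Sigma$, starts from the piecewise linear map with these nodes:

| $s$ | $-2\nu$ | $2\nu$ | $4\nu$ | $6\nu$ | $7\nu$ | $9\nu$ | $13\nu$ | $\beta-2\nu$ | $\beta+13\nu$ |
|---|---|---|---|---|---|---|---|---|---|
| image | $-2\eta$ | $2\eta$ | $3\eta$ | $6\eta$ | $\beta-8\eta$ | $\beta-5\eta$ | $\beta-3\eta$ | $\beta-2\eta$ | $\beta+13\eta$ |

We smooth it by convolution with an even nonnegative mollifier of radius $\kappa^5$. This changes the map by $o(\eta)$, and only within $\kappa^5$ of the nodes. We have $\eta\le\Sigma'\le1/\nu$ everywhere. On the new cores, $\Sigma$ is affine with slope at most $1$.

Define

$$\Psi=\Sigma\circ X,\qquad\Psi_-(s)=\Psi(s+\beta)-\beta,\qquad\psi=\Psi\circ\Psi_-^{-1}.$$

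Thus $\Psi_-=E\Psi E^{-1}$. Both $\Psi$ and $\Psi_-$ equal $s\eta/\nu$ for $|s|\le3\nu/2$. Hence $\psi$ is the identity within $3\eta/2$ of the ends of $B$.

Let $w_k=Z^{-1}\sum_{i<k}(u_iu_{i+1})^{-1}$ for $k\le T$, and $w_k=1$ for $k>T$. For $s\in B$ and $k\ge0$ less than its return time, set

$$\tilde h(s+k\omega)=h\big((1-w_k)\Psi_-(s)+w_k\Psi(s)+k\omega\big).\tag{9}$$

The change of argument preserves every old arc. Near every old marked point, it is the dilation by $\eta/\nu$ on both sides. So $\tilde h$ is a smooth diffeomorphism. Put $h_+(s)=\tilde h(s+\beta)$, and let $g_+$ and $f_+$ be the associated circle map and kick.

**Lemma 3.** *For $q$ large in terms of $r$ and $\omega$, the new data satisfy conditions 1–3, and $\|f_+-f\|_{C^r}\le\kappa$.*

*Proof.* We first compute the control term. The map $\Psi$ preserves return times and $\Psi_-E=E\Psi$. Therefore $g_+=g$ outside the arcs $h(B+k\omega)$, $0\le k<T$.

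Write $\psi_k=(1-w_k)\,\mathrm{id}+w_k\psi$. On those arcs, $g_+$ sends $x=h(\psi_k(y)+k\omega)$ to $h(\psi_{k+1}(y)+(k+1)\omega)$. Wherever $\psi(y)\ne y$, all these arguments lie in cores. It follows that

$$\begin{aligned}g_+(x)-g(x)&=\frac{\psi(y)-y}{Zu_k}&&(0\le k<T),\\g_+^{-1}(x)-g^{-1}(x)&=-\frac{\psi(y)-y}{Zu_k}&&(0<k\le T).\end{aligned}$$

These terms cancel in (7) for $0<k<T$. The control is thus supported on the images of two cores, where

$$(f_+-f)(h(y))=\frac{\psi(y)-y}{Zu_0},\qquad(f_+-f)(h(y+T\omega))=\frac{\psi^{-1}(y)-y}{Zu_T}.\tag{10}$$

To estimate it, write

$$\psi=\Sigma\circ Y\circ(E\Sigma E^{-1})^{-1},\qquad Y=X\circ(EXE^{-1})^{-1}.$$

The map $Y$ is a translated copy of $\xi_\kappa^{\pm1}$ on each $J_i$ with $i\ge1$, and is the identity elsewhere. For $1\le i\le r$, we have $|D^iY^{\pm1}|\lesssim\kappa^{-(2i-1)}$ and $|D^i\Sigma^{\pm1}|\lesssim\kappa^{-5(i-1)}$. The chain rule gives

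$$\psi'\lesssim\kappa^{-1},\qquad\|\psi^{\pm1}-\mathrm{id}\|_{C^r}\lesssim\kappa^{-12r}.\tag{11}$$

Since $h$ is affine on the two cores with slopes $u_0,u_T\gtrsim1$, Eqs. (8) and (10) yield $\|f_+-f\|_{C^r}\lesssim\kappa^{4r}$. This is at most $\kappa$ for large $q$.

For condition 1, note that $\Psi$ and $\Psi_-$ fail to be affine only within $\eta_+$ of $0,\beta,\alpha-\beta,\alpha$ and of the ends of the $J_i$. The translates of these points by $k\omega$, $0\le k<2q$, are new marked points. Moreover, the change of argument in (9) sends new cores into old cores. Hence $\tilde h$ is affine on every new core.

For conditions 2 and 3, put $\delta=\eta u_*/q$. From $h'\ge u_*/q$, $\Sigma'\ge\eta$ and $\xi_\kappa'\ge\kappa$, we obtain:

- $\tilde h'\ge\delta\kappa_+^{8r_++2}$ everywhere;
- $\tilde h'\ge\delta\kappa_+^{8r_+}$ on the new long arcs of index at most $T_+$;
- $\tilde h'\ge\delta\kappa$ on $J_0$ and $J_{i_*}$.

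Conversely, choose $T<k<q$ with $u_k=u_*$. The slope on the core of $J_i+k\omega$ is at most $u_*\kappa^{l_i}$. At the two peaks of the profile, this gives slopes at most $u_*\kappa_+^{8r_+}$ and $u_*\kappa_+^{8r_++2}$. Conditions 2 and 3 follow, because $u_*\le1$, $\delta\kappa\ge e^{-\sqrt{q_+}}$ and $\eta/q\ge1/q_+$. ∎

*Iteration.* We repeat this step and index the stages by $j$. The rates $\Lambda_j=q_j^{-1}\ln(1/\kappa_j)$ satisfy

$$\Lambda_0\ge\frac1{100r_0},\qquad\frac{\Lambda_j}{100r_{j+1}}\le\Lambda_{j+1}\le\Lambda_j.$$

Thus $\kappa_j$ stays in the required range. Condition 4 persists because $g'+(g^{-1})'=2+f'$ and $\sum\kappa_j<1$.

The numbers $v_j=\sqrt{q_j}/4$ satisfy $v_{j+1}\ge e^{v_j}$. Hence $\log^*q_j\ge j+1$, and

$$\kappa_j^{-1}\ge\exp\!\big[q_j(100r_j)^{-\log^*q_j}\big].\tag{12}$$

For the $C^r$ example, keep $r_j=r$. For the $C^\infty$ example, let $r_j\to\infty$ slowly. We increase it only when $q_j$ exceeds the thresholds required in Secs. III C–E for the new value, and slowly enough that $100r_j\le\sigma(\log^*q_j)$ for large $j$.

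The kicks converge in the required class to a limit $f_\infty$. The maps $g_j$ are uniformly bi-Lipschitz and have rotation number $\omega$. A subsequence therefore converges uniformly, together with the inverses. Equation (7) passes to the limit, so $F_{f_\infty}$ has a torus of frequency $\omega$.

We also need to locate the later controls. By (9) and (10), the control following $f_+-f$ is supported on the images under $h\circ\Psi_-$ of the cores of $J_0$ and $J_{i_*}$. Both images lie in $h([13\eta,\alpha-\eta])$. The first of them contains the corresponding interval for the next stage. By induction,

$$\operatorname{supp}(f_\infty-f_+)\subset h([13\eta,\alpha-\eta])\pmod1.\tag{13}$$

### D. A Birkhoff pair with large residues

Fix a stage with $j$ large, and put $\Delta(y)=y+\beta-\psi(y)$ for $y\in B$. For $0\le t\le12$, we have $\psi(t\eta)=\Sigma(t\nu)$. So $\psi$ has two corners, each rounded over a length $\lesssim\kappa^5$. At $4\eta$, its slope goes from $1/2$ to $3/2$. At $9\eta$, it goes from $3/2$ to $1/2$.

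Consider sequences of type $(p,q)$ of the form

$$x_k=h(t_k+k\omega),\qquad t_0=y,\quad t_T=y',\quad t_q=y+\beta,$$

subject to

$$\eta<t_k<\alpha-\eta\quad(0\le k\le q),\qquad t_{q-1}>\beta+\eta.\tag{14}$$

Under these conditions, only affine pieces of $h$ enter the equation of motion. With $I_k=u_ku_{k+1}(t_{k+1}-t_k)$ and indices modulo $q$, the equation for the kick $f_+$ reads

$$I_k-I_{k-1}=u_k\,(f_+-f)(x_k).$$

By (10), $I_k$ jumps only at $k=0$ and $k=T$. It equals $(y'-y)/Z$ for $0\le k<T$, and $(y+\beta-y')/Z_1$ for $T\le k<q$. Writing the second value as $\ell/Z$, the equations become

$$y'=\psi(y)+\ell,\qquad\psi(y+\ell)=\psi(y)+\ell,\qquad\ell=\frac Z{Z+Z_1}\Delta(y).\tag{15}$$

At either corner $y_c\in\{4\eta,9\eta\}$, the choice $y=y_c-\ell/2$ solves the middle equation whenever $y$ and $y+\ell$ lie on the adjacent affine pieces. The last equation is then linear in $\ell$. Its solution satisfies $\ell\approx\kappa^4$, which is much larger than the rounding length and much smaller than $\eta$.

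For both solutions, $t_k$ varies monotonically from $y$ to $y'$ and then to $y+\beta$. The last increment is $\lesssim1/Z_1$. Hence (14) holds.

The points $x_0,\dots,x_{q-1}$ lie in the disjoint arcs $h(B+k\omega)$, which are ordered like the points $kp/q$. Both orbits are therefore Birkhoff orbits. By (13), $f_\infty=f_+$ near them.

In the variables $(t,I)$, the monodromy matrix is

$$\begin{pmatrix}1&Z_1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\(a_2-1)/Z&1\end{pmatrix}\begin{pmatrix}1&Z\\0&1\end{pmatrix}\begin{pmatrix}1&0\\(a_1-1)/Z&1\end{pmatrix},$$

where $a_1=\psi'(y)$ and $a_2=1/\psi'(y+\ell)$. Its trace is $a_1+a_2+(a_1a_2-1)Z_1/Z$. The corners $4\eta$ and $9\eta$ give, respectively,

$$R_+=\frac{Z_1}{6Z}+\frac5{24},\qquad R_-=-\frac{Z_1}{2Z}-\frac38.$$

Since $Z_1/Z\approx\kappa^{-4}$, both residues exceed $1/\kappa$ in absolute value. With (12), this proves (6).

### E. Identifying the minimizing orbit

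It remains to show that the orbit at $9\eta$ is the unique minimizer. We need three properties of $\Delta$ on $B$.

- (a) $\Delta(9\eta)=(14+o(1))\eta$, and $\Delta(y)\le(14+o(1))\eta$ forces $y=9\eta+o(\eta)$.
- (b) If $\Delta(y)<\beta/3$, then $|\psi(y)-\beta|\le\Delta(y)$.
- (c) If $\psi(y)\ge\alpha-q^{-\tau}/2$, then $\psi(y)-y\le9\eta$.

To check them, write $y=\Psi_-(s)$. Then $\psi(y)=\Psi(s)$ and $\Delta=\Psi(s+\beta)-\Psi(s)$. There are four ranges of $s$.

1. For $0\le s\le13\nu$, the table applies. Up to $o(\eta)$, $\Delta$ is at least $\beta$ for $s\le6\nu$. It is then piecewise linear, with values $15\eta,14\eta,16\eta$ at $7\nu,9\nu,13\nu$.
2. For $13\nu\le s\le\beta/2$, the interval $[s,s+\beta]$ contains $[\beta-2\nu,\beta+13\nu]$. So $\Delta\ge(15-o(1))\eta$.
3. For $s\ge\beta/2$ and $s+\beta<\alpha+7\nu$, it contains a subinterval of $[\beta,\alpha]$ of length $\beta/2-7\nu$. Since $|\Psi-\mathrm{id}|\le14\eta$ on $[\beta,\alpha]$, we get $\Delta\ge\beta/3$.
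4. For $s+\beta\ge\alpha+7\nu$, it contains $[\alpha,\alpha+7\nu]$. So $\Delta\ge\beta-9\eta$.

These estimates give (a). In (b), we must have $s\le\beta/2$, so $0\le\beta-\psi(y)=\Delta(y)-y$. In (c), we have $s\ge\alpha-\beta/2-14\eta$, which is in the fourth range.

Now introduce

$$\mathcal L(x,x')=\int_{g_+(x)}^{x'}\big(g_+^{-1}(s)-x\big)\,ds\ \ge\ \frac{(x'-g_+(x))^2}{2b_0}.$$

By (7), the sum $\mathcal A=\sum\mathcal L(x_k,x_{k+1})$ has the same gradient as the action for $f_+$ on sequences of type $(p,q)$. The two therefore differ by a constant.

*An upper bound on the minimum.* Start at $h(9\eta)$ and follow $g_+$ for $T$ steps, at no cost. Then close the sequence using the increments $t_{k+1}-t_k=\Delta(9\eta)/(Z_1u_ku_{k+1})$. This gives $\mathcal A=\Delta(9\eta)^2/(2Z_1)$.

The later controls change action differences by at most $2q\kappa_+$, which is negligible in comparison. Every minimizer $(x_k)$ for $f_\infty$ thus satisfies

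$$\mathcal A\le\frac{(14+o(1))^2\eta^2}{2Z_1},\qquad\sum_{k=0}^{q-1}|x_{k+1}-g_+(x_k)|\le C\sqrt q\,\eta u_*,\tag{16}$$

where $C$ depends only on $b_0$.

*Locating a minimizer.* Define $\bar h=h$, except that

$$\bar h(\psi(y)+k\omega)=h(\psi_k(y)+k\omega)\qquad(y\in B,\ 1\le k\le T).$$

Extend $\psi$ from $B$ to the circle $\mathbb R/\mathbb Z$ by the identity. Then $g_+(\bar h(v))=\bar h(\psi(v)+\omega)$ for all $v$.

By (11), $\bar h'\ge u_k\min(1,1/\psi')\gtrsim\kappa^{8r+1}$ on the cores with $1\le k\le T$. In particular, $\bar h'\ge u_*/q$ everywhere. Writing $x_k=\bar h(v_k)$, we obtain from (16)

$$v_{k+1}=\psi(v_k)+\omega+\epsilon_k,\qquad\epsilon:=\sum_{k=0}^{q-1}|\epsilon_k|\le Cq^{3/2}\eta=o(q^{-\tau-1}).$$

Summing over a period gives $\sum(\psi(v_k)-v_k)\ge\beta/2$. After shifting the index and subtracting an integer, we may therefore assume that $v_0=y\in B$ and $\psi(y)-y\ge\beta/(2q)$. With (c), this gives $\epsilon<\psi(y)<\alpha-\epsilon$.

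The arcs $B+k\omega$, $0<k<q$, miss $B$. By induction,

$$v_k-k\omega=\psi(y)+\sum_{i<k}\epsilon_i\in B\qquad(1\le k\le q).$$

At $k=q$, this reads $\Delta(y)=\sum\epsilon_k$. By (b), all the numbers $v_k-k\omega$, $1\le k\le q$, are then within $2\epsilon$ of $\beta$. They lie in the core of $B$.

*A lower bound on its action.* The estimate for $\bar h'$ on the cores and (16) give $\sum_{k<T}|\epsilon_k|\lesssim\kappa$. For the last step,

$$u_{q-1}|\epsilon_{q-1}|=|g_+^{-1}(x_q)-x_{q-1}|,$$

and $u_{q-1}\ge u_0/b_0$ gives $|\epsilon_{q-1}|\lesssim\kappa$. Each remaining step contributes exactly $\frac12u_ku_{k+1}\epsilon_k^2$ to $\mathcal A$. By the Cauchy–Schwarz inequality,

$$\mathcal A\ge\frac{(\Delta(y)-o(\eta))^2}{2Z_1}.$$

Comparing with (16) and using (a), we find $y=9\eta+o(\eta)$.

The minimizer therefore satisfies (14) and avoids the support (13). It solves (15), with $\ell\approx\kappa^4$. On $[8\eta,10\eta]$, the function $y\mapsto\psi(y+\ell)-\psi(y)$ is nonincreasing, and it is strictly decreasing near $9\eta-\ell/2$. So (15) forces $y=9\eta-\ell/2$. The minimizer is the orbit with residue $R_-$. Discarding finitely many stages completes the proof of Theorem 2. ∎

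## Concluding remarks

One residue can prove that a rotational torus is destroyed, whatever the regularity the torus might have had. For Diophantine convergents, the required size of $q^{-1}\ln|R|$ is exponentially small in $\log^*q$, and this form is optimal for $C^r$ maps.

In particular, none of the thresholds $1$, $q^{100}$, $e^{\sqrt q}$ or $e^{q/\ln\ln q}$ is sufficient, even for $C^\infty$ maps and the golden mean. Both members of a Birkhoff pair can exceed all of them at infinitely many convergents while the torus persists. The separate check of the breakup performed in [4] therefore cannot be dropped in general.

We have not determined the best base $\theta$. For $C^r$ maps, it lies between $1/(100r)$ and $191/192$. Our examples are not analytic, so a lower threshold may hold for analytic systems such as the forced pendulum. Librational tori and the creation of tori by vanishing residues are not treated here.
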